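\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\folner}{F{\o}l}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Spectral distribution without regularity assumptions]{Spectral distribution and $L^2$-isoperimetric profile of groups without regularity assumptions}
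\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$L^2$-isoperimetric profile, spectral distribution, F{\o}lner function, diagonal product}

\begin{abstract}
Bendikov, Pittet and Sauer proved that the spectral distribution $N$ of an amenable group is equivalent to $1/\Lambda^{-1}$ if the $L^2$-isoperimetric profile $\Lambda$ is such that $\Lambda\circ\exp$ is doubling. We bound $N$ from both sides in terms of $\Lambda$ for every symmetric random walk on every countable group. After taking logarithms, their formula holds with no regularity assumption. It holds as it stands if $\log\Lambda^{-1}(\lambda)$ is a convex function of $\lambda^\beta$ for some $\beta<1$, and this threshold is exact: we construct two finitely generated amenable groups with equivalent profiles, convex for $\beta=1$, whose spectral distributions and return probabilities are inequivalent. The construction also shows that Cheeger's inequality is not sharp for groups and that F{\o}lner's function does not determine the return probability. This answers questions of Pittet and Saloff-Coste.
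\end{abstract}

\maketitle

\section{Introduction}

Does the \emph{$L^2$-isoperimetric profile} $\Lambda$ of a finitely generated amenable group determine the \emph{spectral distribution} $N$ of its Laplace operator near zero?

\smallskip
Bendikov, Pittet and Sauer \cite[Theorem~1.3]{BPS} answered this by the formula
\begin{equation}\label{eq:formula}
N(\lambda)\simeq\frac{1}{\Lambda^{-1}(\lambda)},
\end{equation}
provided that $\Lambda\circ\exp$ is doubling, that is, $\Lambda(v^2)\ge c\Lambda(v)$ for large $v$. Virtually nilpotent groups violate this assumption, but satisfy \eqref{eq:formula} by work of Varopoulos and of Gromov and Shubin \cite{GS}. It was left open in \cite{BPS} whether some amenable group escapes both cases. Regularity assumptions also enter the theory of Coulhon and Grigor'yan \cite{CG}, which computes the return probability from $\Lambda$, and they persist in later work. Brieussel and Zheng \cite{BZ} verify the doubling property for their groups, and Hutchcroft \cite{Hut} describes the relation between $\Lambda$ and the return probability under such assumptions.

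We give an estimate of $N$ that needs no assumption (Theorem~\ref{thm:main}), and deduce \eqref{eq:formula} from a convexity condition that contains both known cases (Theorem~\ref{thm:convex}). We then show that the condition is sharp and that the answer to the opening question is no (Theorem~\ref{thm:sharp}). The examples also settle the corresponding question for F{\o}lner's function (Theorem~\ref{thm:folner}).

\subsection{Basic notions}
Let $\mu$ be a symmetric probability measure on a countable group $\Gamma$. Write $\rho(s)f(x)=f(xs)$. The \emph{Laplace operator} on $l^2(\Gamma)$ and its energy are
\[
\Delta=\sum_s\mu(s)(\id-\rho(s)),\qquad
\cE(f)=\langle\Delta f,f\rangle=\frac12\sum_s\mu(s)\|\rho(s)f-f\|_2^2 .
\]
If $E_\lambda$ is the spectral projection of $\Delta$ for $[0,\lambda]$, then the \emph{spectral distribution} and the continuous-time \emph{return probability} are
\[
N(\lambda)=\langle E_\lambda\delta_e,\delta_e\rangle,\qquad
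q(t)=\langle e^{-t\Delta}\delta_e,\delta_e\rangle=\int e^{-t\lambda}\,dN(\lambda).
\]
The \emph{$L^2$-isoperimetric profile} and its generalized inverse $V=\Lambda^{-1}$ are
\[
\Lambda(v)=\inf\bigl\{\cE(f)/\|f\|_2^2:\ 1\le|\supp f|\le v\bigr\},\qquad
V(\lambda)=\inf\{v\ge1:\ \Lambda(v)\le\lambda\}\in[1,\infty].
\]
Since $\Lambda(v)$ depends only on $\lfloor v\rfloor$, we have $\Lambda(v)>\lambda$ if and only if $v<V(\lambda)$.

The notation $f\preceq g$ means that $f(x)\le Cg(C'x)$ for some $C,C'>0$, near zero or near infinity according to the context. We write $f\simeq g$ if $f\preceq g\preceq f$, and call the equivalence \emph{dilatational} if one can take $C=1$.

A symmetric measure on a finitely generated group is \emph{admissible} if it has finite second moment and generating support. Changing the admissible measure changes $V$ and $N$ near zero only dilatationally \cite[Section~1.1 and Theorem~1.10]{BPS}. For an admissible measure on an infinite amenable group, $q(t)\simeq\mu^{(2t)}(e)$ near infinity \cite[Proposition~3.1]{BPS}. Our statements on $q$ therefore apply to discrete time as well.

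\subsection{The formula without regularity}
The next two theorems are proved in Section~\ref{sec:main}.

\begin{theorem}\label{thm:main}
Let $\mu$ be a symmetric probability measure on a countable group. For all $\lambda>0$ and $K>1$,
\[
\frac{1-1/K}{V(\lambda/K)}\ \le\ N(\lambda)\ \le\ \inf_{t\ge0}e^{\lambda t}q(t)\ \le\
4\exp\Bigl(-\int_1^\infty\log V(2s\lambda)\,\frac{ds}{s^2}\Bigr)\ \le\ \frac{4}{V(2K\lambda)^{1-1/K}} .
\]
In particular, for every admissible measure on an infinite finitely generated amenable group,
\[
\log\frac1{N(\lambda)}\simeq\log\Lambda^{-1}(\lambda)\quad\text{near zero.}
\]
\end{theorem}

The tools behind this theorem are classical. The first inequality is a Faber--Krahn inequality of the kind established by Rumin \cite{Rum}. The upper bound uses Nash's method as developed by Grigor'yan and Coulhon \cite{Gri,Cou}, and its last form has an analogue for finite graphs due to Arora, Barak and Steurer \cite{ABS}. The integral form is what locates the limit of validity of \eqref{eq:formula}.

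\begin{definition}
Let $0<\beta\le1$. A non-increasing function $U:(0,\infty)\to[1,\infty)$ is \emph{$\beta$-convex} if $x\mapsto\log U(x^{1/\beta})$ is convex.
\end{definition}

\begin{theorem}\label{thm:convex}
In the setting of Theorem~\ref{thm:main}, let $U$ be $\beta$-convex with $U\preceq\Lambda^{-1}$ near zero.
\begin{enumerate}
\item If $\beta<1$, then $N\preceq1/U$. In particular, \eqref{eq:formula} holds whenever $\Lambda^{-1}$ is equivalent to a $\beta$-convex function with $\beta<1$.
\item If $\beta=1$, then $N(\lambda)\le C/U\bigl(C\lambda\log(1/\lambda)\bigr)$ near zero, for some constant $C$.
\end{enumerate}
\end{theorem}

The functions $\max(1,\lambda^{-d/2})$ are $\beta$-convex for every $\beta$. Up to equivalence, so is $L^{-1}$ whenever $L$ decreases to zero and $L\circ\exp$ is doubling (Lemma~\ref{lem:doubling}). Thus Theorems~\ref{thm:main} and~\ref{thm:convex} contain the nilpotent case of \eqref{eq:formula} and \cite[Theorems~1.3 and~1.4]{BPS}, and they require no moment condition. They also cover the intermediate functions $\exp((\log^+(1/\lambda))^a)$, $a>1$, which belong to neither case.

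\subsection{Sharpness}
Our main contribution is that the exponent $\beta=1$ is a true threshold, even for finitely supported measures. Fix a non-decreasing unbounded function $\omega:[e,\infty)\to[1,\infty)$ with $\omega(r)\le\log r$. It may grow as slowly as one likes.

\begin{theorem}\label{thm:sharp}
There are finitely generated elementary amenable groups $\Gamma,\Gamma'$ and a $1$-convex function $U$ such that the following hold for all admissible measures.
\begin{enumerate}
\item $\Lambda_\Gamma^{-1}\simeq U\simeq\Lambda_{\Gamma'}^{-1}$ near zero, dilatationally.
\item $N_{\Gamma'}\simeq1/U$ near zero.
\item For every $K>0$,
\[
\limsup_{\lambda\to0}\ N_\Gamma(\lambda)\,\Lambda_\Gamma^{-1}\Bigl(K\lambda\,\frac{\log(1/\lambda)}{\omega(1/\lambda)}\Bigr)=\infty .
\]
\item The return probabilities of $\Gamma$ and $\Gamma'$ are not equivalent.
\end{enumerate}
\end{theorem}

By (3), formula \eqref{eq:formula} is false for $\Gamma$, and the factor $\log(1/\lambda)$ in Theorem~\ref{thm:convex}~(2) cannot be replaced by one of smaller order. By (1)--(4), no other formula can take its place: the equivalence class of $\Lambda$ determines neither that of $N$ nor that of $q$. Both groups lie outside the two cases treated in \cite{BPS}.

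The construction, carried out in Section~\ref{sec:sharp}, is modelled on the discrete cube $\{0,1\}^n$. The cube has $\binom nj$ eigenvalues of order $j/n$, while a set with Dirichlet eigenvalue at most $Kj/n$ has density at least $e^{-CKj}$. These numbers disagree when $\log(n/j)$ is much larger than $K$. The discrepancy is familiar from higher-order Cheeger inequalities \cite{LOT}, and it disappears if $\{0,1\}$ is replaced by a large alphabet. We place such product spaces in a single group, at a sparse sequence of scales. For this we borrow from Brieussel and Zheng \cite{BZ} the idea of spreading out the generators of an expander and forming a diagonal product. Our factors are finite wreath products, and the effects we use occur at volumes where a factor is nearly exhausted.

\begin{remark}
We do not claim that the exponent $1-1/K$ in Theorem~\ref{thm:main} is optimal. We also do not know finitely presented groups with the properties in Theorem~\ref{thm:sharp}.
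\end{remark}

\subsection{F{\o}lner's function}
Given a finite symmetric generating set $S$, let $\partial\Omega$ be the set of points of $\Omega$ with a neighbor outside $\Omega$, and let $\folner(r)$ be the least cardinality of a finite set with $|\partial\Omega|<|\Omega|/r$. Cheeger's inequality and its easy converse give
\begin{equation}\label{eq:cheeger}
\folner(c\lambda^{-1/2})\le\Lambda^{-1}(\lambda)\le\folner(C/\lambda).
\end{equation}
Pittet \cite{Pit} asked whether the left inequality is always an equivalence. Pittet and Saloff-Coste \cite{PSC} conjectured that $\folner$ and $\Lambda$ carry the same information. Hutchcroft \cite[Section~1.2]{Hut} recounts the history of both problems and answers the first positively for diffusive walks. The equivalence also holds for the groups of \cite{BZ}. In general, both answers are negative.

\begin{theorem}\label{thm:folner}\leavevmode
\begin{enumerate}
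\item The group $\Gamma$ of Theorem~\ref{thm:sharp} satisfies, for every $K>0$,
\[
\limsup_{r\to\infty}\ \frac{\Lambda_\Gamma^{-1}\bigl(K/(r\,\omega(r))\bigr)}{\folner_\Gamma(Kr)}=\infty .
\]
In particular, $\Lambda_\Gamma^{-1}(r^{-2})\not\preceq\folner_\Gamma(r)$.
\item There are two finitely generated amenable groups with equivalent F{\o}lner functions whose $L^2$-isoperimetric profiles, spectral distributions and return probabilities are all inequivalent.
\end{enumerate}
\end{theorem}

So along a sequence of scales it is the right inequality in \eqref{eq:cheeger} that is sharp, up to the factor $\omega$.

\subsection{Structure of the paper}
Section~\ref{sec:main} contains the general estimates. Section~\ref{sec:marked} prepares the examples by studying direct and wreath products. Theorems~\ref{thm:sharp} and~\ref{thm:folner} are proved in Sections~\ref{sec:sharp} and~\ref{sec:folner}.

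\section{Proof of the general estimates}\label{sec:main}

\subsection{The lower bound}
We state it in a form that will also detect multiplicities. If $\Gamma$ is a subgroup of a discrete group $\widehat\Gamma$, then $\Delta$ acts on $l^2(\widehat\Gamma)$ by the same formula, as a direct sum of copies of itself indexed by the cosets $x\Gamma$. Hence $\langle E_\lambda\delta_x,\delta_x\rangle=N(\lambda)$ for every $x\in\widehat\Gamma$.

\begin{lemma}\label{lem:count}
Let $f_1,\dots,f_m\in l^2(\widehat\Gamma)$ be orthonormal and supported in a finite set $Y$, with $\cE(f_i)\le\lambda'$ for all $i$. Then $N(\lambda)\ge(1-\lambda'/\lambda)\,m/|Y|$ for $\lambda>\lambda'$.
\end{lemma}

\begin{proof}
As $\id-E_\lambda\le\Delta/\lambda$, we have $\langle E_\lambda f_i,f_i\rangle\ge1-\lambda'/\lambda$. The sum of these $m$ numbers is at most the trace of the compression of $E_\lambda$ to $l^2(Y)$, which is $|Y|N(\lambda)$.
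\end{proof}

\subsection{The two-sided estimate}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the first inequality we may assume $V(\lambda/K)<\infty$. Apply Lemma~\ref{lem:count} with $m=1$ and $|Y|\le V(\lambda/K)$, and let $\lambda'$ decrease to $\lambda/K$. The second inequality follows from $q(t)\ge e^{-\lambda t}N(\lambda)$. The fourth follows by restricting the integral to $[1,K]$.

Consider the third inequality, and call its integral $I$. If $V(2\lambda)=\infty$, then $\Delta\ge2\lambda$, and the infimum is zero. Otherwise put $Y=\log V(2\lambda)$, so that $I\le Y$. If $Y\le\log4$, take $t=0$. Now assume $Y>\log4$.

Let $u\ge0$ with $\|u\|_1=1$, and let $v\ge1$. The function $u_0=(u-1/v)_+$ has at most $v$ points in its support, and $u_0^2\ge u^2-2u/v$. Therefore
\[
\cE(u)\ge\cE(u_0)\ge\Lambda(v)\bigl(\|u\|_2^2-2/v\bigr).
\]
Take $u=e^{-t\Delta/2}\delta_e$, for which $\|u\|_2^2=q(t)$ and $\cE(u)=-q'(t)$, and take $v=4/q(t)$. We find that $y(t)=\log(4/q(t))$ satisfies $y'\ge\Lambda(e^y)/2$. Since $\Lambda(e^y)>2\lambda$ for $y<Y$, the function $y$ reaches $Y$ at a time $T\le\int_0^Y2\,dy/\Lambda(e^y)$. Thus
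\[
e^{\lambda T}q(T)=4e^{\lambda T-Y}\le4\exp\Bigl(-\int_0^\infty\Bigl(1-\frac{2\lambda}{\Lambda(e^y)}\Bigr)_+dy\Bigr).
\]
We have $(1-2\lambda/a)_+=\int_1^\infty 1_{\{a>2s\lambda\}}s^{-2}ds$, and the set $\{y\ge0:\Lambda(e^y)>2s\lambda\}$ has length $\log V(2s\lambda)$. By Fubini's theorem, the integral in the exponent equals $I$.

For the last assertion, take $K=2$. For the groups in question, $V(\lambda)$ is finite and tends to infinity as $\lambda\to0$.
\end{proof}

\subsection{Convexity and doubling}
\begin{proof}[Proof of Theorem~\ref{thm:convex}]
As $U$ is non-increasing and $V\ge1$, there is $A\ge1$ with $V(\lambda)\ge U(A\lambda)/A$ for all $\lambda>0$. Put $w=\log U$, and let $\nu$ be the probability measure $s^{-2}ds$ on $[1,\infty)$. Theorem~\ref{thm:main} gives
\[
N(\lambda)\le4A\exp\Bigl(-\int w(2As\lambda)\,d\nu(s)\Bigr).
\]
If $\beta<1$, then $\int s^\beta d\nu=1/(1-\beta)$. By Jensen's inequality, the integral above is at least $w\bigl(2A(1-\beta)^{-1/\beta}\lambda\bigr)$. Together with the lower bound of Theorem~\ref{thm:main}, this proves (1).

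If $\beta=1$ and $\lambda<1$, let $X(s)=\min(s,1/\lambda)$. Then $\int X\,d\nu=1+\log(1/\lambda)$. Since $w\ge0$, we have $w(2As\lambda)\ge w(2AX(s)\lambda)-w(2A)$. Jensen's inequality now bounds the integral below by $w\bigl(2A\lambda(1+\log(1/\lambda))\bigr)-w(2A)$, which proves (2).
\end{proof}

\begin{lemma}\label{lem:doubling}
Let $L$ be a positive non-increasing function tending to zero, with $L(v^2)\ge cL(v)$ for large $v$, where $0<c<1$. Then $L^{-1}$ is dilatationally equivalent near zero to a function that is $\beta$-convex for every $\beta$.
\end{lemma}

\begin{proof}
The function $W=\log L^{-1}$ satisfies $W(c\lambda)\ge2W(\lambda)>0$ on some interval $(0,\lambda_0]$. Let $w(\lambda)=\int_\lambda^{\lambda_0}W(s)\,ds/s$ on this interval, and $w=0$ beyond it. Then $w$ is a non-increasing convex function of $\log\lambda$, hence a convex function of $\lambda^\beta$. Splitting the integral at the points $c^{-j}\lambda$ gives, near zero and for a fixed large $m$,
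\[
W(e\lambda)\le w(\lambda)\le2\log(1/c)\,W(\lambda)\le W(c^m\lambda).
\]
So $e^w$ is the required function.
\end{proof}

In this situation $L^{-1}(c\lambda)\ge L^{-1}(\lambda)^2$, so outer constants can be absorbed into the dilation. This recovers the dilatational form of the statements in \cite{BPS}.

\section{Properties of marked groups}\label{sec:marked}

From now on, all groups are amenable. The letters $C,c$ denote positive absolute constants, which may change from line to line.

A \emph{marked group} is a group with a finite generating tuple $S$. For $p\in\{1,2\}$ and finitely supported $f\ne0$, put
\[
\cE_p(f)=\sum_{s\in S}\|\rho(s)f-f\|_p^p,\qquad
\cR_p(f)=\frac{\cE_p(f)}{\|f\|_p^p},\qquad
V_p(\eps)=\min\{|\supp f|:\ \cR_p(f)\le\eps\}.
\]
The symbols $N$ and $q$ will refer to $\Delta=\sum_{s\in S}(2-\rho(s)-\rho(s)^{-1})$. This is a multiple of the Laplace operator of an admissible measure, so Section~\ref{sec:main} applies with $V=V_2$. (The infimum defining $\Lambda(v)$ is attained, because only connected supports matter.) By the co-area formula, $V_1(1/r)\simeq\folner(r)$ dilatationally.

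We record three elementary facts.
\begin{itemize}
\item[(a)] If $\overline\Gamma$ is a marked quotient of $\Gamma$, then $V_{p,\Gamma}\ge V_{p,\overline\Gamma}$ and $q_\Gamma\le q_{\overline\Gamma}$. For the first, take $l^p$-norms along the fibers. For the second, sum the heat kernel along them.
\item[(b)] If $\Gamma\le\widehat\Gamma$ and $f$ is a function on $\widehat\Gamma$ with $\cR_p(f)\le\eps$, then $V_{p,\Gamma}(\eps)\le|\supp f|$. Indeed, the restriction of $f$ to some coset $x\Gamma$ satisfies the same inequality.
\item[(c)] Call an injective map $\iota$ from a subset $\Sigma$ of a marked group to a group with a corresponding tuple a \emph{labelled embedding} if $\iota(xs)=\iota(x)s$ whenever $s\in S$ and $x,xs\in\Sigma$. If $f\ge0$ is supported in $\Sigma$, then $\cR_p(\iota_*f)\le\cR_p(f)$. This holds because additional edges can only lower the energy: $|a-b|^p\le a^p+b^p$ for $a,b\ge0$.
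\end{itemize}

A direct product is marked by the union of the two markings. So is a wreath product $B\wr G$, whose elements are the pairs $(b,g)$ with $g\in G$ and $b:G\to B$ finitely supported. Here a generator of $G$ multiplies $g$ on the right, and a generator of $B$ multiplies $b(g)$ on the right. Let $f(b,g)=\psi(g)\prod_{y\in G}\phi_y(b(y))$, with $\phi_y=\delta_e$ for $y\notin\supp\psi$. Separation of variables gives
\begin{equation}\label{eq:wreath-test}
\cR_p(f)=\cR_p(\psi)+\sum_{y}\frac{|\psi(y)|^p}{\|\psi\|_p^p}\,\cR_p(\phi_y),\qquad
|\supp f|=|\supp\psi|\prod_y|\supp\phi_y| .
\end{equation}

\begin{lemma}\label{lem:concentration}
If $16|J|\le V_p(\eps)$, then $\|f1_J\|_p^p\le2\cE_p(f)/\eps+\|f\|_p^p/8$ for every finitely supported $f$.
\end{lemma}

\begin{proof}
Assume $J\ne\emptyset$ and $f\ne0$. Let $a^p=\|f\|_p^p/(16|J|)$ and $f_0=(|f|-a)_+$. Then $|\supp f_0|<16|J|$, so $\eps\|f_0\|_p^p\le\cE_p(f_0)\le\cE_p(f)$. Sum the inequality $|f|^p\le2f_0^p+2a^p$ over $J$.
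\end{proof}

The next lemma is known in substance. See \cite{CGL} for direct products, and Erschler \cite{Ers} ($p=1$) and Saloff-Coste and Zheng \cite{SZ} ($p=2$) for wreath products. We include a proof, since the form of the constants matters.

\begin{lemma}\label{lem:products}
Let $G,G'$ be marked groups, and put $v=V_{p,G}(\eps)$ and $v'=V_{p,G'}(\eps)$.
\begin{enumerate}
\item $V_{p,G\times G'}(\eps/3)\ge vv'/16$ and $V_{p,G\times G'}(2\eps)\le vv'$.
\item If $\eps\le1$, then $\log_2V_{p,(\bbZ/2)\wr G}(\eps/10)\ge v/16$ and $\log_2V_{p,(\bbZ/2)\wr G}(\eps)\le2v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The upper bound comes from tensor products. For the lower bound, let $0<|\supp f|<vv'/16$, and let $J$ be the set of $z\in G'$ with $|\supp f(\cdot,z)|\ge v$. Then $16|J|<v'$. For $z\notin J$ we have $\|f(\cdot,z)\|_p^p\le\cE_p(f(\cdot,z))/\eps$. To handle $z\in J$, apply Lemma~\ref{lem:concentration} to $z\mapsto\|f(\cdot,z)\|_p$, whose energy is at most the part of $\cE_p(f)$ coming from $G'$. Adding up, we get $\|f\|_p^p\le2\cE_p(f)/\eps+\|f\|_p^p/8$. So $\cR_p(f)>\eps/3$.

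(2) The upper bound follows from \eqref{eq:wreath-test}, with $\phi_y$ constant for $y\in\supp\psi$. For the lower bound, let $\log_2|\supp f|\le v/16$, and let $\mathcal U$ be the set of lamp configurations occurring in $\supp f$. A nonempty subgraph of a cube with minimal degree $d$ has at least $2^d$ vertices. Removing vertices of minimal degree one at a time, we can therefore order $\mathcal U$ so that, for each $b\in\mathcal U$, the set
\[
J_b=\{g:\ b+\delta_g\text{ lies in }\mathcal U\text{ and comes after }b\}
\]
has at most $v/16$ elements. Let $J=\{(b,g):b\in\mathcal U,\ g\in J_b\}$.

Let $a$ be the lamp generator. Each pair $\{z,za\}$ contains a point, say $z$, with $z\in J$ or $f(z)=0$. Also $|f(z)|^p+|f(za)|^p\le3|f(z)|^p+2|f(z)-f(za)|^p$. Summing over the pairs, and then applying Lemma~\ref{lem:concentration} to each $f(b,\cdot)$, we obtain
\[
\|f\|_p^p\le3\|f1_J\|_p^p+\|\rho(a)f-f\|_p^p\le6\cE_p(f)/\eps+\tfrac38\|f\|_p^p .
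\]
So $\cR_p(f)\ge5\eps/48>\eps/10$.
\end{proof}

Let $Z=(\bbZ/2)\wr((\bbZ/2)\wr\bbZ)$. Since $V_{p,\bbZ}(\eps)$ is comparable to $\eps^{-1/p}$, two applications of Lemma~\ref{lem:products}~(2) give
\begin{equation}\label{eq:Z}
\exp(c\eps^{-1/p})\le\log V_{p,Z}(\eps)\le\exp(C\eps^{-1/p}),
\end{equation}
on the left for small $\eps$, and on the right for all $\eps\le1$.

\section{Proof of sharpness}\label{sec:sharp}

\subsection{Expanders spread along a cycle}
The group $\SL_3(\bbF_2[X])$ is generated by the twelve elementary matrices $s_1,\dots,s_{12}$ with off-diagonal entry $1$ or $X$. These are involutions. The group is a lattice in $\SL_3(\bbF_2((1/X)))$, so it has property~(T) \cite[Sections~1.4 and~1.7]{BHV}.

Sending $X$ to a generator of $\bbF_{2^u}^\times$ maps it onto $Q_u=\SL_3(\bbF_{2^u})$, and no $s_i$ becomes trivial. We have $2^{8u-1}\le|Q_u|\le2^{8u}$. By property~(T), there is $\kappa>0$ such that
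\begin{equation}\label{eq:T}
\sum_i\tfrac12(\id-\pi(s_i))\ge\kappa
\end{equation}
for every $u\ge1$ and every nontrivial irreducible unitary representation $\pi$ of $Q_u$.

For an integer $\ell\ge1$, let
\[
G(\ell,u)=Q_u\wr(\bbZ/12\ell\bbZ).
\]
We mark it by the shift $\tau$ and by $\sigma_1,\dots,\sigma_{12}$, where $\sigma_i$ is the lamp $s_i$ at position $i\ell$. Note that $\log|G(\ell,u)|\ge84\ell\log2$, and that this logarithm increases by at most $C\ell$ when $u$ increases by one.

\begin{lemma}\label{lem:kazhdan}
For every unitary representation $\pi$ of $G(\ell,u)$, every vector $\xi$ and every $g\in G(\ell,u)$,
\[
\|\pi(g)\xi-\xi\|^2\le C\ell^2\sum_{s\in S}\|\pi(s)\xi-\xi\|^2 .
\]
\end{lemma}

\begin{proof}
Let $A_i=\langle s_i\rangle^{12\ell}\le Q_u^{12\ell}$. Going once around the cycle shows that the elements of $A_i$, as well as the powers of $\tau$, have word length at most $24\ell$. The inequality thus holds for these elements.

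Let $P_i$ be the projection onto the $A_i$-fixed vectors. A nontrivial irreducible representation of $Q_u^{12\ell}$ has a nontrivial tensor factor, and an $A_i$-fixed vector is fixed by the copy of $s_i$ acting on that factor. So \eqref{eq:T} gives $\sum_i(\id-P_i)\ge\kappa$ on the orthogonal complement of the $Q_u^{12\ell}$-fixed vectors. If $\xi'$ is the component of $\xi$ in this complement, then
\[
\kappa\|\xi'\|^2\le\sum_i\|\xi-P_i\xi\|^2\le\sum_i\max_{a\in A_i}\|\pi(a)\xi-\xi\|^2 .
\]
Every $g$ has the form $a\tau^j$ with $a\in Q_u^{12\ell}$, and $\|\pi(a)\xi-\xi\|\le2\|\xi'\|$.
\end{proof}

Below the scale $\ell$, these groups look like $\bbL=(\bbZ/2)^{12}\wr\bbZ$, marked by the shift and the twelve basis vectors at position $0$. To be precise, let $\Omega_m\subset\bbL$ consist of the pairs $(\eta,x)$ with $\supp\eta\cup\{x\}\subset[0,m)$. Let $\phi_m(\eta,x)=\min(x+1,m-x)$ on $\Omega_m$, and $\phi_m=0$ elsewhere. Then
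\begin{equation}\label{eq:tent}
|\Omega_m|\le2^{13m},\qquad\cR_p(\phi_m)\le Cm^{-p}.
\end{equation}
For $m\le\ell$ there is a labelled embedding $\iota:\Omega_m\to G(\ell,u)$. It keeps the cursor $x$ and puts the lamp $s_i^{\eta_i(y)}$ at position $y+i\ell$, for $0\le y<m$ and $1\le i\le12$. These positions are distinct modulo $12\ell$.

\subsection{The finite blocks}
A \emph{block of spacing $\ell$} is a marked group $F=B\wr G$ with $B=G(\ell,u)$ and $G=G(\ell,u')$. We write $n=|G|$ and $h=\log|B|$. Thus $\log|F|=nh+\log n$ and $h\ge\ell$.

\begin{lemma}\label{lem:block}
Let $F$ be a block of spacing $\ell$.
\begin{enumerate}
\item $\log V_{2,F}(\lambda)\ge nh(1-C\lambda\ell^2)$ for all $\lambda>0$.
\item If $0<\eps\ell^p\le1$, then $\log V_{p,F}(C\eps)\le nh(1-\eps\ell^p/2)+h+\log n$.
\item For $0\le j\le n$, there are $\binom nj$ orthonormal functions on $F$ with $\cR_2\le j/(n\ell^2)$.
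\item If $|B|\ge n$, then $q_F(Cnh\ell^2)\le e^{1-nh}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in G$, let $\Pi_y$ be the average of the operators $\rho(b)$ over the lamp group $yBy^{-1}$ at $y$. Put $\cD=\sum_y(\id-\Pi_y)$. Apply Lemma~\ref{lem:kazhdan} to the subgroups $G$ and $B$. For $b\in B$ it gives
\[
\|\rho(yby^{-1})f-f\|_2\le2\|\rho(y)f-f\|_2+\|\rho(b)f-f\|_2\le C\ell\,\cE_2(f)^{1/2}.
\]
Hence $\|f-\Pi_yf\|_2^2\le C\ell^2\cE_2(f)$ for each $y$, and so
\begin{equation}\label{eq:comparison}
\cD\le C_1n\ell^2\Delta
\end{equation}
with an absolute constant $C_1$.

(1) The uniform probability measure on $m\ge4$ points satisfies the logarithmic Sobolev inequality
\[
\Ent(|f|^2)\le\frac{\log(m-1)}{1-2/m}\Var(f)\le2\log m\,\Var(f),
\]
where $\Ent(g)=\mathbb E[g\log(g/\mathbb Eg)]$. This inequality tensorizes \cite[Theorem~A.1 and Lemma~3.2]{DSC}. Apply it on each left coset of $B^G$. On such a coset, Jensen's inequality gives $\Ent(|f|^2)\ge\log(|B|^n/|\supp f|)\,\mathbb E|f|^2$. Summing over the cosets and using \eqref{eq:comparison}, we get
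\[
(nh-\log|\supp f|)\,\|f\|_2^2\le2h\langle\cD f,f\rangle\le2C_1nh\ell^2\cE_2(f).
\]

(2) Choose $J\subset G$ with $|J|=\lfloor n\eps\ell^p\rfloor$. In \eqref{eq:wreath-test}, take $\psi=1$, take $\phi_y=\iota_*\phi_\ell$ for $y\in J$, and take $\phi_y=1$ otherwise. By (c) and \eqref{eq:tent}, $\cR_p(f)\le C\ell^{-p}|J|/n\le C\eps$. Since $\log|\Omega_\ell|\le h/2$, we have $\log|\supp f|\le\log n+nh-|J|h/2$.

(3) Let $\chi$ be the character of $B$ that is trivial on the lamps and has $\chi(\tau)=e^{2\pi i/(12\ell)}$. Then $\cR_2(\chi)\le\ell^{-2}$. The functions $f_J(b,g)=\prod_{y\in J}\chi(b(y))$ with $|J|=j$ are pairwise orthogonal. By \eqref{eq:wreath-test}, they satisfy $\cR_2(f_J)\le j/(n\ell^2)$.

(4) By \eqref{eq:comparison} and the min-max principle,
\[
q_F(2C_1nh\ell^2)\le\frac{\operatorname{Tr}e^{-2h\cD}}{|F|}
=\Bigl(\frac{1+(|B|-1)e^{-2h}}{|B|}\Bigr)^n\le e^{-nh}\bigl(1+|B|^{-1}\bigr)^n\le e^{1-nh}.\qedhere
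\]
\end{proof}

\subsection{The diagonal product}
Let $F_k=B_k\wr G_k$, $k\ge1$, be blocks with spacings $\ell_k$ and parameters $n_k,h_k$. Let $D_k$ be positive numbers such that
\begin{gather}
|n_kh_k-D_k|+h_k+\log n_k\le D_k^{2/3},\label{eq:fit}\\
\ell_{k+1}\ge2(D_1+\dots+D_k).\label{eq:lacunary}
\end{gather}
These conditions imply $\ell_{k+1}\ge2\ell_k$ and $\sum_{i<k}\log|F_i|\le\ell_k$. Each block has $26$ marked generators. Let $\Gamma_0\le\prod_kF_k$ be the group generated by the $26$ diagonal elements, and let
\[
\Gamma=\Gamma_0\times Z\ \le\ \widehat\Gamma=\prod_kF_k\times Z .
\]
The factor $Z$ will absorb error terms. Note that each $F_k\times Z$ is a marked quotient of $\Gamma$.

Let $\Sigma_m\subset\bbL\wr\bbL$ consist of the pairs $(b,g)$ such that $g\in\Omega_m$, $\supp b\subset\Omega_m$, and $b$ has values in $\Omega_m$. If $m\le\ell_k$, then applying $\iota$ to the cursor, to the positions and to the values gives a labelled embedding $\Sigma_m\to F_k$.

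Consider a word of length $j$ with $m=2j+1\le\ell_k$. Start it at the point of $\Sigma_m$ where $g$ and all $b(y)$, $y\in\Omega_m$, equal $\tau^j$. The resulting path stays in $\Sigma_m$. So the word is trivial in $F_k$ if and only if it is trivial in $\bbL\wr\bbL$. It follows that $\Gamma_0$ maps onto the solvable group $\bbL\wr\bbL$, with kernel contained in the locally finite group $\bigoplus_kF_k$. Hence $\Gamma$ is elementary amenable.

\begin{lemma}\label{lem:transfer}
Let $\ell_k<\eps^{-1/p}\le\ell_{k+1}$. There is a function $\theta$ on the product of the factors of $\widehat\Gamma$ other than $F_k$ such that, for every $f\neq0$ on $F_k$,
\[
\cR_p(f\otimes\theta)\le C(\cR_p(f)+\eps),\qquad\log|\supp\theta|\le\exp(C\eps^{-1/p}).
\]
Here $\cR_p$ on $\widehat\Gamma$ is taken with respect to the generators of $\Gamma$.
\end{lemma}

\begin{proof}
We take $\theta=\theta_1\otimes\theta_2\otimes\theta_3$. On $\prod_{i<k}F_i$, let $\theta_1=1$. It has zero energy, and $\log|\supp\theta_1|\le\ell_k\le\eps^{-1/p}$.

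Let $m=\lceil\eps^{-1/p}\rceil\le\ell_{k+1}$. Formula \eqref{eq:wreath-test}, with $\psi=\phi_m$ and $\phi_y=\phi_m$ for $y\in\Omega_m$, gives a non-negative function supported in $\Sigma_m$ with $\cR_p\le C\eps$. Moreover, $\log|\Sigma_m|\le e^{Cm}$. The labelled embeddings $\Sigma_m\to F_i$, $i>k$, combine to a labelled embedding into $\prod_{i>k}F_i$. Let $\theta_2$ be the image of this function. By (c), $\cR_p(\theta_2)\le C\eps$.

On $Z$, let $\theta_3$ realize $V_{p,Z}(\eps)$, which is bounded by \eqref{eq:Z}. The triangle inequality for the diagonal generators gives
\[
\cR_p(f\otimes\theta)\le2\cR_p(f)+2\cR_p(\theta_2)+\cR_p(\theta_3).\qedhere
\]
\end{proof}

Define $U=e^w$, where
\[
w(\lambda)=\exp(\lambda^{-1/2})+\max_kD_k(1-\lambda\ell_k^2)_+ .
\]
The function $w$ is decreasing and convex, so $U$ is $1$-convex. It depends only on the sequences $(\ell_k)$ and $(D_k)$.

\begin{proposition}\label{prop:profile}
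Near zero, $U(C\lambda)\le V_{2,\Gamma}(\lambda)\le U(\lambda/C)$. If $|B_k|\ge n_k$ for all $k$, then also $N_\Gamma(\lambda)\le1/U(C\lambda)$ near zero.
\end{proposition}

\begin{proof}
We use the inequality
\begin{equation}\label{eq:absorb}
D^{2/3}\le D\eps/4+16\eps^{-2}\qquad(D,\eps>0).
\end{equation}
It holds because $D^{2/3}>D\eps/4$ forces $D^{1/3}<4/\eps$.

Let $\ell_k<\eps^{-1/p}\le\ell_{k+1}$. Apply Lemma~\ref{lem:transfer} to the function from Lemma~\ref{lem:block}~(2), and use (b), \eqref{eq:fit} and \eqref{eq:absorb}. The result is
\begin{equation}\label{eq:upper}
\log V_{p,\Gamma}(C\eps)\le D_k(1-\eps\ell_k^p/4)+\exp(C\eps^{-1/p}).
\end{equation}
For $p=2$, this is the upper bound on $V_{2,\Gamma}$.

For the lower bound, apply (a) to the quotient $F_k\times Z$. Lemma~\ref{lem:products}~(1), Lemma~\ref{lem:block}~(1) and \eqref{eq:Z} give, for small $\lambda$ and all $k$,
\begin{equation}\label{eq:lower}
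\log V_{2,\Gamma}(\lambda)\ge n_kh_k(1-C\lambda\ell_k^2)_++\exp(c\lambda^{-1/2})-C.
\end{equation}
By \eqref{eq:fit} and \eqref{eq:absorb}, the first term on the right is at least $D_k(1-(C+1)\lambda\ell_k^2)_+-16\lambda^{-2}$. Take the maximum over $k$, and absorb $16\lambda^{-2}+C$ by decreasing $c$. This gives $\log V_{2,\Gamma}(\lambda)\ge w(C\lambda)$.

Finally, assume $|B_k|\ge n_k$. By (a), and because return probabilities decrease in time,
\[
q_\Gamma(t_1+t_2)\le q_{F_k}(t_1)\,q_Z(t_2).
\]
Taking $t_1=0$ or $t_1$ as in Lemma~\ref{lem:block}~(4), and applying Theorem~\ref{thm:main} to $Z$, we get
\[
N_\Gamma(\lambda)\le\inf_{t_1}e^{\lambda t_1}q_{F_k}(t_1)\cdot\inf_{t_2}e^{\lambda t_2}q_Z(t_2)
\le\exp\bigl(1-n_kh_k(1-C\lambda\ell_k^2)_+\bigr)\cdot4V_{2,Z}(4\lambda)^{-1/2}.
\]
So \eqref{eq:lower} also holds with $-\log N_\Gamma(\lambda)$ on the left, and we conclude in the same way.
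\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:sharp}}\label{sub:conclusion}
We choose two sequences of blocks with the same $\ell_k$ and $D_k$. The lamp groups are small in the first sequence and large in the second. Start with $\ell_1=1$, and suppose that $\ell_k$ has been chosen.

\emph{Step 1.} Let $B_k=G(\ell_k,1)$ and $h_k=\log|B_k|$. Choose $\lambda_k<e^{-2}$ so small that
\begin{equation}\label{eq:lambda}
\lambda_k\le\ell_k^{-4},\qquad\omega(\lambda_k^{-1/2})\ge kh_k .
\end{equation}
Since $\omega\le\log$, this implies $\log(1/\lambda_k)\ge2kh_k$.

\emph{Step 2.} Let $G_k=G(\ell_k,u)$, $n_k=|G_k|$ and $D_k=n_kh_k$. Choose $u$ so large that Step~3 is possible, that \eqref{eq:fit} holds, and that
\begin{equation}\label{eq:n}
n_k\lambda_k\ge k\bigl(D_k^{2/3}+\exp(k/\lambda_k)\bigr).
\end{equation}

\emph{Step 3.} Suppose that $D_k$ is large in terms of $\ell_k$. Choose $G_k'$ among the groups $G(\ell_k,\cdot)$, of order $n_k'\in[D_k^{1/2},e^{C\ell_k}D_k^{1/2}]$. Then choose $B_k'$ among the same groups so that $h_k'=\log|B_k'|$ is within $C\ell_k$ of $D_k/n_k'$. As $D_k\to\infty$ with $\ell_k$ fixed, we have $|n_k'h_k'-D_k|=O(D_k^{1/2})$, and $h_k'$ is of order $D_k^{1/2}$. So for large $D_k$, the block $F_k'=B_k'\wr G_k'$ satisfies \eqref{eq:fit} and $|B_k'|\ge n_k'$.

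\emph{Step 4.} Choose $\ell_{k+1}\ge1/\lambda_k$ satisfying \eqref{eq:lacunary}. Then $\ell_k<\lambda_k^{-1/p}\le\ell_{k+1}$ for $p=1,2$.

Let $\Gamma$ and $\Gamma'$ be the groups built from $F_k=B_k\wr G_k$ and from $F_k'$, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Assertions (1) and (2) follow from Proposition~\ref{prop:profile} and the lower bound in Theorem~\ref{thm:main}.

For (3) and (4), let $k$ be large and drop it from the notation. Put $M=n\lambda\ell^2\log(1/\lambda)$. By \eqref{eq:n}, the quantities $\log n$, $D^{2/3}$ and $\exp(C/\lambda)$ are $o(M)$ as $k\to\infty$, and $M\to\infty$. Let $j=\lfloor n\lambda\ell^2\rfloor\ge n\lambda\ell^2/2$. Since $n/j\ge1/(\lambda\ell^2)\ge\lambda^{-1/2}$, we have
\[
\log\binom nj\ge j\log\frac nj\ge\frac M4 .
\]
Tensor the functions of Lemma~\ref{lem:block}~(3) with the function $\theta$ of Lemma~\ref{lem:transfer}, for $p=2$ and $\eps=\lambda$. This gives $\binom nj$ orthogonal functions with $\cR_2\le C\lambda$, all supported in $F\times\supp\theta$. By Lemma~\ref{lem:count}, there is an absolute constant $C_0$ such that
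\begin{equation}\label{eq:many}
\log N_\Gamma(C_0\lambda)\ge\frac M4-D-\log n-\exp(C\lambda^{-1/2})-\log2\ge-D+\frac M5 .
\end{equation}
On the other hand, (a), Lemma~\ref{lem:block}~(1) and \eqref{eq:lambda} give, for each fixed $K'$,
\[
\log V_{2,\Gamma}\Bigl(K'\lambda\,\frac{\log(1/\lambda)}{\omega(\lambda^{-1/2})}\Bigr)
\ge D-Cnh\ell^2\,\frac{K'\lambda\log(1/\lambda)}{kh}=D-\frac{CK'M}{k}.
\]
The sum of the two lower bounds tends to infinity. For any fixed $A>0$ we eventually have $\omega(1/(A\lambda))\ge\omega(\lambda^{-1/2})$. As $K'$ is arbitrary, (3) follows along the sequence $A\lambda_k$, where $A$ accounts for $C_0$ and for the change of measure.

Now let $t=M/(10C_0\lambda)$. By \eqref{eq:many},
\[
\log q_\Gamma(t)\ge-C_0\lambda t+\log N_\Gamma(C_0\lambda)\ge-D+M/10 .
\]
Since $\log(1/\lambda)\ge2kh$, we have $t\ge kD\ell^2/(5C_0)$, while $n'h'\le2D$. So for each fixed $a>0$ and all large $k$, fact (a) and Lemma~\ref{lem:block}~(4) give
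\[
\log q_{\Gamma'}(at)\le1-n'h'\le-D+o(M).
\]
Hence $q_\Gamma(t)/q_{\Gamma'}(at)\to\infty$ as $k\to\infty$, which proves (4).
\end{proof}

\section{F{\o}lner's function and the sharpness of Cheeger's inequality}\label{sec:folner}

We keep the group $\Gamma=\Gamma_0\times Z$ and the parameters of Section~\ref{sub:conclusion}.

\begin{proof}[Proof of Theorem~\ref{thm:folner}~(1)]
Drop the index $k$ again. By \eqref{eq:upper} with $p=1$ and $\eps=\lambda$, and by \eqref{eq:n}, we have for large $k$
\[
\log V_{1,\Gamma}(C\lambda)\le D(1-\lambda\ell/5).
\]
By (a) and Lemma~\ref{lem:block}~(1), for a small absolute constant $c$,
\[
\log V_{2,\Gamma}(c\lambda/\ell)\ge D(1-\lambda\ell/10).
\]
Since $D\lambda\to\infty$, it follows that $V_{2,\Gamma}(c\lambda/\ell)/V_{1,\Gamma}(C\lambda)\to\infty$.

Given $K$, choose a constant $A$ such that $r=1/(A\lambda)$ satisfies $\folner_\Gamma(Kr)\le V_{1,\Gamma}(C\lambda)$. For large $k$, \eqref{eq:lambda} gives $\omega(r)\ge kh\ge k\ell$. Thus $1/(r\omega(r))\le A\lambda/(k\ell)=o(\lambda/\ell)$. This proves the limit relation, for any admissible measure. The last assertion follows because $\omega(r)\le r$.
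\end{proof}

For the second part, we compare a wreath product over $\Gamma$ with a group of prescribed profile. Hutchcroft \cite[Section~1.2]{Hut} pointed out that the following theorem links the two problems.

\begin{theorem}[Brieussel--Zheng {\cite[Theorem~1.1]{BZ}}]\label{thm:BZ}
Let $f:[1,\infty)\to[1,\infty)$ be non-decreasing, with $f(1)=1$ and $x/f(x)$ non-decreasing. There is a finitely generated group such that, for every $p\in[1,2]$ and large $v$, the $l^p$-isoperimetric profile $\inf\{\cR_p(\phi):1\le|\supp\phi|\le v\}$ is comparable to $(f(\log v)/\log v)^p$ up to multiplicative constants.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:folner}~(2)]
For $r\ge1$, let $T(r)=V_{1,\Gamma_0}(1/r)\exp(\exp r)$. By Lemma~\ref{lem:products}~(1) and \eqref{eq:Z}, $T\simeq\folner_\Gamma$. The function $T$ is strictly increasing, and $T(ar)\ge aT(r)$ for $a\ge1$. In particular, outer constants in front of $T$ can be absorbed into dilations.

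For $x\ge1$, let $g(x)=\sup\{r\ge1:T(r)\le T(1)x\}$. Then $g$ is non-decreasing and unbounded, $g(1)=1$, and $g(ax)\le ag(x)$ for $a\ge1$. So Theorem~\ref{thm:BZ} applies to $f(x)=x/g(x)$. It gives an amenable group $H'$ with
\[
\log V_{p,H'}(r^{-p})\simeq T(r)\qquad(p=1,2).
\]
Let $H=(\bbZ/2)\wr\Gamma$. By Lemma~\ref{lem:products}~(2), $\log V_{p,H}\simeq V_{p,\Gamma}$ near zero for $p=1,2$.

For $p=1$, both $\log\folner_H$ and $\log\folner_{H'}$ are therefore dilatationally equivalent to $T$. Hence $\folner_H\simeq\folner_{H'}$. For $p=2$, part (1) gives $V_{2,\Gamma}(r^{-2})\not\preceq T(r)$, and so
\begin{equation}\label{eq:different}
\log V_{2,H}\not\preceq\log V_{2,H'} .
\end{equation}
Thus the $L^2$-isoperimetric profiles are inequivalent. By Theorem~\ref{thm:main}, so are the functions $\log(1/N_H)$ and $\log(1/N_{H'})$, and hence so are $N_H$ and $N_{H'}$.

Finally, suppose that $q_{H'}\preceq q_H$ near infinity. Then there are $A,a>0$ with $q_{H'}(t)\le Aq_H(at)$ for all $t\ge0$. Theorem~\ref{thm:main}, applied to both groups, gives
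\[
\frac1{2V_{2,H'}(\lambda/2)}\le\inf_te^{\lambda t}q_{H'}(t)\le A\inf_te^{\lambda t}q_H(at)\le\frac{4A}{V_{2,H}(4\lambda/a)^{1/2}} .
\]
This contradicts \eqref{eq:different}.
\end{proof}

\end{document}
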